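\documentclass[oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{On Linnik's problem for families of varieties over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask how far a variety of logarithmic height at most $h$ is determined by its Euler factors at the primes of norm at most $h^C$. We show unconditionally that, in a family whose period map has discrete fibres, at most $h^C$ members share these factors, and that they determine a Hodge generic principally polarized abelian variety up to geometric isogeny, apart from at most $h^C$ exceptional moduli points.
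\end{abstract}

\maketitle

\section{Introduction}

The Tate modules of an elliptic curve $E$ over $\Q$ form a compatible system, and by Faltings \cite{Fa83} its Frobenius traces $a_p(E)$ determine $E$ up to isogeny. One would like to know how many traces are needed. This is the 2-dimensional analogue of the problem of the least quadratic non-residue. It has a conditional answer, and an unconditional statistical one modelled on Linnik's theorem on non-residues.

\begin{thm}\label{known}
Consider elliptic curves over $\Q$ of conductor at most $N$.
\begin{enumerate}[(i)]
\item \cite[Section 8]{Se81} Assume the generalized Riemann hypothesis (GRH). If $E$ and $E'$ are not isogenous, then $a_p(E)\ne a_p(E')$ for some good prime $p\ll_{\epsilon}(\log N)^{2+\epsilon}$.
\item \cite{DK00} There is an absolute constant $c$ such that the semistable curves with prescribed $a_p$ for all $p\le(\log N)^{\alpha}$ fall into $O_{\alpha}(N^{c/\alpha})$ isogeny classes.
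\end{enumerate}
\end{thm}

Both statements make sense for other varieties. Fix a number field $K\subseteq\CC$ and write $\hgt$ for the absolute logarithmic Weil height. The \emph{weight} of a finite set of primes $v$ of $K$ is the sum of their $\log Nv$. Let $\mathcal{M}$ be the coarse moduli space of one of the following classes, with a fixed embedding in a projective space:
\begin{itemize}
\item principally polarized abelian varieties of dimension $g\ge1$, in which case $\mathcal{M}=\mathcal{A}_g$;
\item smooth projective curves of genus $g\ge2$;
\item smooth hypersurfaces of a given positive dimension and degree $\ge3$, other than cubic surfaces.
\end{itemize}
A member $Y$ defined over $K$ has \emph{size} at most $h$ if its moduli point has height at most $h$ and its set of bad primes has weight at most $h$. At a good prime, $P_v(Y)$ is the characteristic polynomial of Frobenius on $H^1$ in the first two cases and on the middle cohomology in the third. For abelian varieties one expects the following.

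\begin{conj}\label{conj}
There is a constant $C=C(K,g)$ with this property. If two principally polarized abelian varieties $A,A'$ over $K$ of dimension $g$ and size at most $h$, where $h\ge2$, are not isogenous over $\overline{K}$, then $P_v(A)\ne P_v(A')$ at some good prime with $Nv\le h^C$.
\end{conj}

Under GRH this follows from Faltings' argument and the effective Chebotarev theorem. Without GRH the same argument gives a bound exponential in $h$; see \cite{Ac05} for both. The zero-free half-plane announced in \cite{OAI26} concerns abelian $L$-functions of $\Q$ and $\Q(\sqrt{-3})$, and does not cover the extensions which occur there. On the statistical side, large sieve inequalities extend Theorem \ref{known}.(ii) to families of automorphic representations (see for instance \cite{BTZ22}). They require automorphy, and in a polylogarithmic range of primes they leave a small power of the conductor. In our notation that count is again exponential in $h$.

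We replace the exponential count by a polynomial one, for every family with enough variation of Hodge structure. Call two monic polynomials \emph{similar} if their roots can be paired off so that each ratio is a root of unity. The good primes and the Frobenius polynomials $P_v(x)$ of a point $x$ in the base of a family are recalled in Section \ref{systems}.

\begin{thm}\label{main}
Let $X\subseteq\mathbb{P}^N_K$ be quasi-projective, let $f:Y\to X$ be smooth and projective, and suppose that the period map of $R^if_*\Q$ is non-constant on every curve in $X_{\CC}$. There is a constant $C$ such that, for every $h\ge2$ and every collection of polynomials $(P_v)$, at most $h^C$ points $x\in X(K)$ satisfy both of the following:
\begin{enumerate}[(i)]
\item $\hgt(x)\le h$;
\item $P_v(x)$ is similar to $P_v$ at all good primes with $Nv\le h^C$, apart from a set of weight at most $h$ which may depend on $x$.
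\end{enumerate}
\end{thm}

\begin{cor}\label{main2}
For each $\mathcal{M}$ as above there is a constant $C$ such that, for every $h\ge2$ and every $(P_v)$, the members $Y$ over $K$ of size at most $h$ with $P_v(Y)=P_v$ at all good primes of norm at most $h^C$ fall into at most $h^C$ isomorphism classes over $\overline{K}$.
\end{cor}

These results would still allow every variety to be confused with a few others. For abelian varieties we can also bound the total number of varieties which are confused with anything. We call $A$ \emph{Hodge generic} if its Mumford--Tate group is $\mathrm{GSp}_{2g}$. This holds, for example, if $\mathrm{End}(A_{\overline{K}})=\Z$ and $g$ is odd or equal to $2$ or $6$ (see \cite{Pi98}).

\begin{thm}\label{main3}
There are a constant $C=C(K,g)$ and sets $\mathcal{E}_h\subseteq\mathcal{A}_g(K)$ with $\#\mathcal{E}_h\le h^C$, for $h\ge2$, such that the following holds. Let $A,A'$ be principally polarized abelian varieties over $K$ of dimension $g$ and size at most $h$ which are not isogenous over $\overline{K}$. If $A$ is Hodge generic and its moduli point is not in $\mathcal{E}_h$, then $P_v(A)$ and $P_v(A')$ are not similar at some good prime with $Nv\le h^C$.
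\end{thm}

Note that $\mathcal{E}_h$ does not depend on $A'$. As an example, consider the elliptic curves $y^2=x^3+ax+b$ with integers $|a|,|b|\le H$. After $(\log H)^C$ values of $j$ are set aside, each remaining curve is distinguished, by a prime $p\le(\log H)^C$, from every curve in the box to which it is not geometrically isogenous.

We do not prove Conjecture \ref{conj} in full: we cannot show that $\mathcal{E}_h$ is empty, and we need $A$ to be Hodge generic. We do not compute $C$. Also, our varieties are ordered by size, whereas Theorem \ref{known} orders them by conductor alone.

The proofs draw on several earlier ideas. Ellenberg, Elsholtz, Hall and Kowalski \cite{EEHK09} combined equidistribution of Frobenius over finite fields with Gallagher's larger sieve \cite{Ga71} to get polylogarithmic bounds in one-parameter families; see also \cite{Zy10}. In higher dimension, Walsh \cite{Wa14} showed that most of a set which occupies few residue classes lies on a hypersurface of polylogarithmic degree. We find such a hypersurface by interpolating through the residue classes, as in the list decoding method of Goldreich, Ron and Sudan \cite{GRS00}. The plan of descending through subvarieties, all of which have infinite monodromy, is that of Ellenberg, Lawrence and Venkatesh \cite{ELV23}. Our main task is to make equidistribution uniform along this descent, where both the degrees and the bad primes of the subvarieties grow with $h$.

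Section \ref{section2} contains the tools: monodromy groups, a transversality condition on them, a counting estimate for curves over finite fields, specialization of fundamental groups, elimination and moduli spaces. In Section \ref{cover} we prove a general covering theorem. Theorem \ref{main} and Corollary \ref{main2} are deduced from it in Section \ref{pfmain}, and Theorem \ref{main3} in Section \ref{pfmain3}.

\section{Preliminaries}\label{section2}

Constants, including those implied by $O(\cdot)$ and $\ll$, may depend on $K$, on the fixed families and on the test family of Definition \ref{test}. They never depend on $h$, on $B$, or on the data prescribed at the primes.

\subsection{Compatible systems in families}\label{systems}

Let $f:Y\to X$ be smooth and projective over a quasi-projective $K$-variety, and suppose that $R^if_*\Q$ has constant rank $r$. Spread $f$ out to a smooth projective family over a quasi-projective model $\mathcal{X}$ over $\mathcal{O}_K[1/M_0]$. Fix a prime $\ell$ dividing $M_0$ and an isomorphism $\overline{\Q}_{\ell}\cong\CC$.

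For $z\in\mathcal{X}(\F_q)$, let $P(z)$ be the characteristic polynomial of geometric Frobenius on the stalk of $R^if_*\Q_{\ell}$ at $z$. By \cite{De74} it lies in $\Z[T]$, it is independent of $\ell$, and its roots have absolute value $q^{i/2}$. Dividing the roots by $q^{i/2}$ gives a conjugacy class $\theta(z)$ in the unitary group $\mathrm{U}(r)$. A prime $v\nmid M_0$ is \emph{good} for $x\in X(K)$ if $x$ is a $v$-integral point of $\mathcal{X}$. We then write $P_v(x)$ and $\theta_v(x)$ for the invariants of its reduction.

We also allow a pair of such families over the same $X$. We put $\bU=\mathrm{U}(r)$ for one family and $\bU=\mathrm{U}(r_1)\times\mathrm{U}(r_2)$ for two, so that $\theta(z)$ is always a conjugacy class in $\bU$.

\begin{defn}
Let $Z\subseteq X$ be a smooth, geometrically connected, locally closed subvariety, and let $\mathbf{G}_Z\subseteq\bU_{\CC}$ be the identity component of the Zariski closure of its geometric monodromy group. We denote by $H_Z\subseteq\bU$ a conjugate of a maximal compact subgroup of $\mathbf{G}_Z$.
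\end{defn}

The group $H_Z$ is well defined up to conjugacy in $\bU$. It may be computed from the Betti or from the $\ell$-adic local systems. We use the same notation for a smooth geometrically connected curve over a finite field mapping to $\mathcal{X}$.

\begin{thm}\label{hodge}
On a smooth connected complex variety, consider a polarizable variation of $\Z$-Hodge structure built from smooth projective families.
\begin{enumerate}[(i)]
\item \cite[Section 4.1]{De71} The monodromy invariants form a constant Hodge substructure. In particular the period map is constant if the monodromy is finite.
\item \cite[Section 4.2]{De71}, \cite[Theorem 1]{An92} The connected algebraic monodromy group is semisimple, and is normal in the derived group of the generic Mumford--Tate group.
\end{enumerate}
\end{thm}

\subsection{Transverse subgroups}

\begin{defn}\label{test}
A test family consists of a compact space $\Omega$ and a continuous map $\Omega\times\bU\to[0,1]$, $(\omega,\theta)\mapsto\Phi_{\omega}(\theta)$, such that each $\Phi_{\omega}$ is a class function given by a polynomial of bounded degree in the matrix entries and their complex conjugates.

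A connected semisimple subgroup $H\subseteq\bU$ is transverse if, for every $\omega\in\Omega$ and every $\gamma\in\bU$ normalizing $H$, the function $\Phi_{\omega}$ is not identically zero on $\gamma H$.
\end{defn}

\begin{lem}\label{decay}
There is $\alpha>0$ such that, for every transverse $H$, every $\gamma$ normalizing $H$, every $\omega$ and every $k\ge1$,
$$\int_H\bigl(1-\Phi_{\omega}(\gamma u)\bigr)^k\,du\ll k^{-\alpha},$$
where $du$ is the Haar probability measure.
\end{lem}

\begin{proof}
There are finitely many conjugacy classes of connected semisimple subgroups of $\bU$, so we may fix $H$. Its normalizer is compact. Hence the functions $\phi(u)=\Phi_{\omega}(\gamma u)$ form a compact set $\mathcal{F}$ in a finite-dimensional space of real-analytic functions on $H$, and $0\notin\mathcal{F}$.

Let $(\phi_0,u_0)\in\mathcal{F}\times H$. As $H$ is connected, there are local coordinates at $u_0$ and an integer $j\ge0$ with $\partial_1^j\phi_0(u_0)\ne0$. Then $|\partial_1^j\phi(u)|$ is bounded below for $(\phi,u)$ near $(\phi_0,u_0)$. If a function on an interval has $j$-th derivative bounded below in absolute value, with $j\ge1$, the set where its absolute value is at most $\eta$ has length $O(\eta^{1/j})$. For $j=0$ that set is empty when $\eta$ is small. By Fubini's theorem and compactness there is $\beta>0$ such that $\{\phi\le\eta\}$ has measure $O(\eta^{\beta})$ for all $\phi\in\mathcal{F}$. Taking $\eta=k^{-1/2}$, we bound the integral by $O(k^{-\beta/2})+\exp(-\sqrt{k})$.
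\end{proof}

We need two test families. Write $\ch(\theta)$ for the characteristic polynomial of $\theta$ and $\|\cdot\|$ for the Hermitian norm on coefficients. In both lemmas $m\ge1$ is a fixed integer, and $\kappa>0$ is chosen so that the values lie in $[0,1]$.

\begin{lem}\label{first}
Let $\bU=\mathrm{U}(r)$, $\Omega=\ch(\bU)$ and $\Phi_{\omega}(\theta)=\kappa\|\ch(\theta^m)-\omega\|^2$. Then every non-trivial connected semisimple $H\subseteq\bU$ is transverse.
\end{lem}

\begin{proof}
Let $\gamma$ normalize $H$. After multiplying $\gamma$ by an element of $H$, we may assume that it preserves a maximal torus of $H$ and a Weyl chamber. It then commutes with the non-trivial cocharacter $u$ given by the sum of the positive coroots. The eigenvalues of $(\gamma u(t))^m$, for $|t|=1$, have the form $a_jt^{n_j}$ with some $n_j\ne0$. Hence $\ch(\theta^m)$ is not constant on $\gamma H$.
\end{proof}

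\begin{lem}\label{second}
Let $r=2g\delta$ and $\bU=\mathrm{U}(r)\times\mathrm{U}(r)$. Let $\Omega$ be a point and $\Phi(\theta_1,\theta_2)=\kappa\|\ch(\theta_1^m)-\ch(\theta_2^m)\|^2$. Let $H\subseteq\bU$ be connected and semisimple. Suppose that its two projections are the representations $V_1^{\oplus\delta}$ and $V_2^{\oplus\delta}$, where $\dim V_1=\dim V_2=2g$, and that its image on $V_1$ is $\mathrm{USp}(2g)$. If $H$ is not transverse, then $V_1\cong V_2$.
\end{lem}

\begin{proof}
Let $H'$ be the identity component of the kernel of the first projection, and let $H_1$ be the complementary connected normal subgroup of $H$. Since $\mathrm{USp}(2g)$ is simply connected, $H_1\cong\mathrm{USp}(2g)$. Let $\gamma$ normalize $H$, with $\Phi=0$ on $\gamma H$. Then $\gamma$ normalizes $H'$, hence also $H_1$. All automorphisms of $H_1$ are inner, so we may assume that $\gamma$ centralizes $H_1$.

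Let $T$ be a maximal torus of $H_1$, and let $\chi_{j,1},\dots,\chi_{j,r}$ be its weights on $V_j^{\oplus\delta}$. For $u\in T$, the $j$-th component of $(\gamma u)^m$ has eigenvalues $a_{j,k}\chi_{j,k}(u)^m$, where the $a_{j,k}$ are constants. For each $u$, some permutation matches the two lists. A connected torus is not a finite union of proper real-analytic subsets, so one permutation works for all $u$. Setting $u=1$ shows that it matches the constants. It therefore matches the $\chi_{j,k}^m$, and so the $\chi_{j,k}$.

Thus $V_1$ and $V_2$ have the same formal character on $H_1$, and are isomorphic as representations of $H_1$. In particular $H_1$ is irreducible on $V_2$. By Schur's lemma the connected semisimple group $H'$ acts trivially on $V_2$, as it does on $V_1$.
\end{proof}

\subsection{Curves over finite fields}

The next result is a quantitative form of Deligne's equidistribution theorem \cite[Section 3.5]{De80}. What matters is that it is uniform in the curve and in its monodromy group.

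\begin{prop}\label{curve}
There is $c\in(0,1/2]$ with the following property. Let $\mathcal{C}$ be a smooth, affine, geometrically connected curve over $\F_q$, with Euler characteristic $\chi(\mathcal{C})$ and a morphism to $\mathcal{X}$. Suppose that the local systems are tame on $\mathcal{C}$ and that $H_{\mathcal{C}}$ is transverse. Then for every $\omega\in\Omega$,
$$\#\{z\in\mathcal{C}(\F_q):\Phi_{\omega}(\theta(z))=0\}\ll(1+|\chi(\mathcal{C})|)\,q^{1-c}.$$
\end{prop}

\begin{proof}
We may assume that $\mathcal{C}(\F_q)$ is not empty. Twist the local systems to weight zero and semisimplify them. This does not change the geometric monodromy, which is semisimple by \cite[3.4.1]{De80}. Let $\mathbf{G}_0\subseteq\mathbf{G}\subseteq\bU_{\CC}$ be the Zariski closures of the images of the geometric fundamental group and of the Weil group. Both are reductive. After conjugation, $\bU$ contains a maximal compact subgroup $J$ of $\mathbf{G}$. As $\mathbf{G}_0$ is normal, $J_0=J\cap\mathbf{G}_0$ is maximal compact in $\mathbf{G}_0$. Its identity component is $H_{\mathcal{C}}$.

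The group $\mathbf{G}/\mathbf{G}_0$ is commutative and reductive. Hence the semisimple parts of the Frobenius elements at the points of $\mathcal{C}(\F_q)$ all have the same image in it. Their eigenvalues have absolute value $1$, so they are conjugate in $\mathbf{G}$ to elements of a single coset $\gamma J_0\subseteq J$. This coset is a finite union of cosets $\gamma'H_{\mathcal{C}}$, with $\gamma'$ normalizing $H_{\mathcal{C}}$.

Put $b=1+|\chi(\mathcal{C})|$. An irreducible representation $\sigma$ of $\bU$ gives a tame lisse sheaf of weight zero on $\mathcal{C}$. Its $H^0_c$ vanishes. Frobenius has trace $q\tr(\gamma\mid\sigma^{J_0})$ on its $H^2_c$. Its $H^1_c$ has dimension at most $b\dim\sigma$ by the Euler--Poincar\'e formula, and has weights at most $1$ by \cite[3.3.1]{De80}. The trace formula gives
\begin{equation}\label{weyl}
\sum_{z\in\mathcal{C}(\F_q)}\tr\sigma(\theta(z))=q\int_{J_0}\tr\sigma(\gamma u)\,du+O\bigl(b\dim\sigma\cdot q^{1/2}\bigr).
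\end{equation}

Expand the class function $\psi=(1-\Phi_{\omega})^k$ on $\bU$ as $\sum a_{\sigma}\tr\sigma$. Since $0\le\psi\le1$, we have $|a_{\sigma}|\le1$. The polynomial functions of degree $O(k)$ on $\bU$ form a space which is stable under left and right translations and has dimension $O(k^{\nu})$, for a constant $\nu$. It contains all matrix coefficients of each $\sigma$ with $a_{\sigma}\ne0$. Hence $\sum|a_{\sigma}|\dim\sigma\ll k^{\nu}$. The number to be bounded is at most $\sum_z\psi(\theta(z))$, and by \eqref{weyl} and Lemma \ref{decay} this sum is
$$\ll qk^{-\alpha}+bk^{\nu}q^{1/2}.$$
Take $k=\lceil q^{1/(2\alpha+2\nu)}\rceil$.
\end{proof}

\subsection{Specialization of fundamental groups}

\begin{thm}\label{tame}
\cite[Expos\'e XIII]{SGA1}; see also \cite[Section 8.17]{Ka90}. Let $\mathcal{S}$ be a regular connected noetherian scheme whose generic point has characteristic zero. Let $L$ be the complement in $\mathbb{P}^1_{\mathcal{S}}$ of a divisor which is finite \'etale over $\mathcal{S}$. For each geometric point $s$ of $\mathcal{S}$, the map $\pi_1(L_s)\to\pi_1(L)$ factors through the tame quotient, and its image is independent of $s$ up to conjugacy.
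\end{thm}

\begin{lem}\label{lines}
Let $\Delta\in\mathcal{O}_K[1/M][t_1,\dots,t_e]$ be monic of positive degree in $t_e$, with discriminant $D\ne0$ in that variable. Over $\mathcal{O}_K[1/M]$, put
$$\mathcal{T}=\{\Delta\ne0\}\subseteq\A^e,\qquad\mathcal{S}=\{D\ne0\}\subseteq\A^{e-1}.$$
For each geometric point $s$ of $\mathcal{S}$, of any characteristic, the map $\pi_1(\mathcal{T}_s)\to\pi_1(\mathcal{T})$ factors through the tame quotient, and has the same image as $\pi_1(\mathcal{T}_{\overline{K}})$.
\end{lem}

\begin{proof}
The image of $\pi_1(\mathcal{T}_{\overline{K}})$ is normal in $\pi_1(\mathcal{T})$. The divisor $\{\Delta=0\}\cup\{t_e=\infty\}$ is finite \'etale over $\mathcal{S}$. By Theorem \ref{tame}, it suffices to show that $\pi_1(\mathcal{T}_s(\CC))\to\pi_1(\mathcal{T}(\CC))$ is onto for $s\in\mathcal{S}(\CC)$.

The part of $\mathcal{T}(\CC)$ above $\mathcal{S}(\CC)$ is a fibre bundle with fibre $\mathcal{T}_s(\CC)$, and its fundamental group surjects onto $\pi_1(\mathcal{T}(\CC))$. So the image of $\pi_1(\mathcal{T}_s(\CC))$ is normal. As $\Delta$ is monic, the line above $s$ meets every irreducible component of $\{\Delta=0\}$, and does so transversally. The image therefore contains a meridian of each component. These meridians normally generate $\pi_1(\mathcal{T}(\CC))$, because $\CC^e$ is simply connected.
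\end{proof}

\subsection{Elimination}

A polynomial over $\Q$ has \emph{complexity} at most $B$, where $B\ge2$, if its degree is at most $B$ and its coefficients can be written over a common denominator using integers of absolute value at most $\exp(B)$. The number of variables will always be bounded.

\begin{lem}\label{elim}
Start from polynomials of complexity at most $B$.
\begin{enumerate}[(i)]
\item Each of the following has complexity $B^{O(1)}$: a product of two of them; a resultant or discriminant; a factor which is monic in one variable; the result of a linear substitution with integer coefficients of absolute value at most $\exp(B)$.
\item A non-constant polynomial in $t_1,\dots,t_e$ becomes a constant multiple of a monic polynomial in $t_e$ after a substitution $t_j\mapsto t_j+\lambda_jt_e$ $(j<e)$ with integers $0\le\lambda_j\le B$.
\end{enumerate}
\end{lem}

\begin{proof}
In (i), for resultants and discriminants expand the Sylvester determinant, and for factors use the lemmas of Gauss and Gelfond \cite[Section 1.6]{BG06}. The other cases are immediate. In (ii), the top homogeneous part cannot vanish at every point $(\lambda_1,\dots,\lambda_{e-1},1)$ of the stated grid.
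\end{proof}

\begin{defn}
Let $0\le e\le n$. An $e$-system $W$ in $\A^n$ consists of coordinates $t_1,\dots,t_n$, obtained from the standard ones by a matrix in $\mathrm{GL}_n(\Z)$, and of squarefree polynomials
$$F_j\in\Q[t_1,\dots,t_e][t_j]\qquad(e<j\le n),$$
each monic of positive degree in $t_j$. It has complexity at most $B$ if the $F_j$ do and the entries of the matrix have absolute value at most $\exp(B)$. We also write $W$ for the scheme $\{F_{e+1}=\dots=F_n=0\}$.
\end{defn}

The scheme $W$ is finite and flat over $\A^e$, of degree at most $B^n$. It need not be irreducible.

\subsection{Moduli spaces}

\begin{lem}\label{moduli}
Let $\mathcal{M}$ be one of the moduli spaces of the introduction. It is a finite disjoint union of locally closed $K$-subvarieties $X_a$, each having a finite \'etale cover $X_a'\to X_a$ which is the classifying map of a family over $X_a'$. The covers may be taken of a common degree $\delta$. Regard these families as smooth projective families over the $X_a$. Then:
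\begin{enumerate}[(i)]
\item their period maps are non-constant on every curve;
\item if $Y/K$ has moduli point $x\in X_a(K)$, and $v$ is good for both $Y$ and $x$, then $P_v(x)$ is similar to $P_v(Y)^{\delta}$.
\end{enumerate}
\end{lem}

\begin{proof}
A suitable subscheme of a Hilbert scheme carries a family and surjects onto $\mathcal{M}$. Choose a closed point in its fibre over a generic point of $\mathcal{M}$ and spread it out to a finite \'etale cover. Noetherian induction gives the $X_a'$, and taking disjoint copies makes the degrees equal.

Statement (i) is the Torelli theorem for abelian varieties and curves, and the infinitesimal Torelli theorem \cite[Theorem 9.8]{Gr69} for hypersurfaces. For (ii), the fibre at $x$ becomes a disjoint union of $\delta$ copies of $Y$ over a finite extension of $K$. So a suitable power of a Frobenius element at $v$ has the same eigenvalues on the two cohomology groups.
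\end{proof}

\section{The proofs}\label{section3}

\subsection{A covering theorem}\label{cover}

Fix one or two families over $X$ as in Section \ref{systems}, and a test family. Nothing is assumed about the period maps. Let $h\ge2$, and choose $\omega_v\in\Omega$ for each prime $v$. For $Q\ge1$, let $\Sigma(Q)$ be the set of $x\in X(K)$ such that $\hgt(x)\le h$ and
$$\Phi_{\omega_v}(\theta_v(x))=0$$
at all good primes with $Nv\le Q$, apart from a set of weight at most $h$. The set $\Sigma(Q)$ shrinks as $Q$ grows. Call a smooth, geometrically connected, locally closed subvariety $Z\subseteq X$ \emph{terminal} if it is a point or if $H_Z$ is not transverse.

\begin{thm}\label{covering}
There is a constant $C$, independent of $h$ and of the $\omega_v$, such that $\Sigma(h^C)$ is covered by at most $h^C$ terminal subvarieties.
\end{thm}

By noetherian induction, $X$ is a finite union of locally closed subvarieties, each finite \'etale over a principal open subset of an affine space. We may treat them separately. So assume that there is a finite \'etale map
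$$\pi:X\to\{F_0\ne0\}\subseteq\A^n_K.$$
Taking norms in the course of the induction, we may arrange that $F_0$ has coefficients in $\Z$. After enlarging $M_0$, which only discards finitely many primes, we may assume that $\pi$ is finite \'etale over $\mathcal{O}_K[1/M_0]$. Note that $\hgt(\pi(x))\ll h$ whenever $\hgt(x)\le h$.

\begin{prop}\label{step}
There is a constant $C_1$ with the following property. Let $e\ge1$ and let $W$ be an $e$-system of complexity at most $B$, where $B\ge h$. Then there is an $(e-1)$-system $W'$ of complexity $B^{O(1)}$ such that $\Sigma(B^{C_1})\cap\pi^{-1}(W)$ is covered by $\pi^{-1}(W')$ and $B^{O(1)}$ terminal subvarieties.
\end{prop}

The proof takes four steps. In the first three, the exponents in $B^{O(1)}$ do not depend on $C_1$.

\subsubsection{The \'etale part of $W$}

The algebra $\Q[t_1,\dots,t_n]/(F_{e+1},\dots,F_n)$ is free over $\Q[t_1,\dots,t_e]$. Write the characteristic polynomial of multiplication by $F_0$ as $T^aR(T)$, with $R(0)\ne0$. It is an iterated resultant of $T-F_0$ with the $F_j$, so it has complexity $B^{O(1)}$. Put
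$$\Delta_1=t_1\cdot R(0)\cdot\prod_{j>e}\operatorname{disc}_{t_j}F_j\in\Q[t_1,\dots,t_e].$$
This polynomial is not constant. By Lemma \ref{elim}.(ii), after changing the first $e$ coordinates we have $\Delta_1=\lambda\Delta_2$, with $\lambda\in\Q^{\times}$ and $\Delta_2$ monic in $t_e$. Let $\Delta$ be the monic squarefree part of $\Delta_2$, and let $D\ne0$ be its discriminant in $t_e$.

Let $M$ be a positive integer divisible by $M_0$ and by the denominators of all these polynomials, such that $\lambda$ and some coefficient of $D$ are units in $\Z[1/M]$. By Lemma \ref{elim}.(i), the polynomials have complexity $B^{O(1)}$ and we can take $\log M\le B^{O(1)}$.

Define $\mathcal{T}$ and $\mathcal{S}$ as in Lemma \ref{lines}. The monic polynomial $\Delta_2$ divides a power of $\Delta$ over $\Z[1/M]$. Hence $R(0)$ and the discriminants of the $F_j$ are units on $\mathcal{T}$. It follows that the part $W_{\mathcal{T}}$ of $W$ above $\mathcal{T}$ is finite \'etale over $\mathcal{T}$. On $W_{\mathcal{T}}$ we have $F_0^aR(F_0)=0$, while $F_0$ and $R(F_0)$ generate the unit ideal. So $\{F_0\ne0\}$ is open and closed in $W_{\mathcal{T}}$. Therefore
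$$\mathcal{V}=\pi^{-1}(W_{\mathcal{T}})\subseteq\mathcal{X}$$
is finite \'etale over $\mathcal{T}$, of degree $B^{O(1)}$. It may be empty.

Since $\mathcal{V}$ is regular, its connected components correspond to those of $\mathcal{V}_K$. There are $B^{O(1)}$ of them. We ignore those without a $K$-point. The remaining ones have geometrically connected generic fibre. Those whose generic fibre is terminal are set aside; they are the terminal subvarieties of the proposition. Let $\mathcal{V}^*$ be the union of the rest.

\subsubsection{Counting modulo $v$}

For $v\nmid M$, let $\F_v$ be the residue field, and let $R_v\subseteq\F_v^e$ be the image under $(t_1,\dots,t_e)$ of
$$\{z\in\mathcal{V}^*(\F_v):\Phi_{\omega_v}(\theta(z))=0\}.$$
We claim that
\begin{equation}\label{few}
\#R_v\le B^{O(1)}(Nv)^{e-c}.
\end{equation}

Put $q=Nv$ and let $\mathcal{Z}$ be a component of $\mathcal{V}^*$. For $s\in\mathcal{S}(\F_v)$, consider the curve $\mathcal{Z}_s$, which is a finite \'etale cover of the punctured line $\mathcal{T}_s$. By Lemma \ref{lines}, the geometric fundamental groups of $\mathcal{T}_s$ and of $\mathcal{T}_K$ have the same image in $\pi_1(\mathcal{T})$. Hence $\mathcal{Z}_s$ is geometrically connected, and it has the same geometric monodromy group as $\mathcal{Z}_K$. In particular $H_{\mathcal{Z}_s}$ is transverse.

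The same lemma shows that the cover $\mathcal{Z}_s\to\mathcal{T}_s$ and the local systems on $\mathcal{Z}_s$ are tame. Thus
$$|\chi(\mathcal{Z}_s)|=\deg(\mathcal{Z}/\mathcal{T})\cdot(\deg_{t_e}\Delta-1)\le B^{O(1)}.$$
By Proposition \ref{curve}, each pair $(\mathcal{Z},s)$ contributes at most $B^{O(1)}q^{1-c}$ points to $R_v$. There are at most $q^{e-1}$ values of $s$. Finally $D$ is nonzero modulo $v$, so at most $q^{e-1}\deg D$ points of $\F_v^e$ fail to lie above $\mathcal{S}$. This proves \eqref{few}.

\subsubsection{The auxiliary polynomial}

Put $Q=B^{C_1}$ and $k=\lceil Q^{1-c/(2e)}\rceil$. By the prime ideal theorem, for $C_1$ large the primes of norm at most $Q$ have total weight between $Q/2$ and $2Q$.

The polynomials in $\Z[t_1,\dots,t_e]$ of degree less than $k$ in each variable form a lattice of rank $k^e\ge Q^{e-c/2}$. Let $\Lambda$ be the sublattice of those which vanish on $R_v$ for all $v\nmid M$ with $Nv\le Q$. By \eqref{few}, its index $I$ satisfies
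$$\log I\le\sum_{Nv\le Q,\ v\nmid M}\#R_v\cdot\log Nv\le B^{O(1)}Q^{e+1-c}.$$
Minkowski's theorem gives a nonzero $G\in\Lambda$ whose coefficients have absolute value at most $I^{1/k^e}$. Their logarithms are thus at most $B^{O(1)}Q^{1-c/2}$.

Let $x\in\Sigma(Q)\cap\mathcal{V}^*(K)$, and let $\tau\in K^e$ consist of the first $e$ coordinates of $\pi(x)$. We show that $G(\tau)=0$. The coordinates of $\pi(x)$ and the nonzero numbers $F_0(\pi(x))$ and $\Delta(\tau)$ have height $B^{O(1)}$. For $\xi\in K^{\times}$, the primes at which $\xi$ is not a unit have weight at most $2[K:\Q]\hgt(\xi)$. Hence, apart from a set of weight $B^{O(1)}$, every $v$ with $Nv\le Q$ satisfies all of the following:
\begin{itemize}
\item $v\nmid M$ and $\pi(x)$ is $v$-integral;
\item $F_0(\pi(x))$ and $\Delta(\tau)$ are units at $v$, so that $x$ is a $v$-integral point of $\mathcal{V}^*$;
\item $\Phi_{\omega_v}(\theta_v(x))=0$.
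\end{itemize}
At such a prime $\tau$ reduces into $R_v$, so $G(\tau)$ has positive valuation. If $G(\tau)\ne0$, we obtain
$$\frac{Q}{2}-B^{O(1)}\le2[K:\Q]\hgt(G(\tau))\le B^{O(1)}\bigl(Q^{1-c/2}+k\bigr)\le B^{O(1)}Q^{1-c/(2e)}.$$
This is false for all $B\ge2$ once $C_1$ is large enough. We fix such a $C_1$. Then $G(\tau)=0$, and $G$ has complexity $B^{O(1)}$.

\subsubsection{The next system}

We have shown that each point of $\Sigma(Q)\cap\pi^{-1}(W)$ lies on one of the terminal components or is a zero of $G\Delta$. Change the first $e$ coordinates so that $G\Delta$ is a constant multiple of a monic polynomial in $t_e$, and let $F_e'$ be its monic squarefree part. For $j>e$, form
$$\prod_{\xi}F_j(t_1,\dots,t_{e-1},\xi,t_j)\in\Q[t_1,\dots,t_{e-1}][t_j],$$
where $\xi$ runs over the roots of $F_e'$ as a polynomial in $t_e$. This product is a resultant, and it is monic in $t_j$. Let $F_j'$ be its monic squarefree part. The polynomials $F_e',\dots,F_n'$ define an $(e-1)$-system $W'$ containing all points of $W\cap\{G\Delta=0\}$. It has complexity $B^{O(1)}$ by Lemma \ref{elim}. This proves Proposition \ref{step}.\qed

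\begin{proof}[Proof of Theorem \ref{covering}]
Start with the $n$-system $\A^n$ and $B=h$, and apply Proposition \ref{step} $n$ times. Every complexity which occurs, and hence every value of $Q$, is at most $h^{O(1)}$. So for $C$ large, $\Sigma(h^C)$ is covered by $h^{O(1)}$ terminal subvarieties and the preimage of a $0$-system of complexity $h^{O(1)}$. That preimage has $h^{O(1)}$ points.
\end{proof}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{main2}}\label{pfmain}

We may assume that $R^if_*\Q$ has constant rank $r$. Choose $m$ divisible by the order of every root of unity of degree at most $r^2$ over $\Q$. If two monic polynomials of degree $r$ over $\Z$ are similar, then the $m$-th powers of their roots agree, with multiplicities.

Use the test family of Lemma \ref{first}. For each $v$, the polynomial $\ch(\theta_v(x)^m)$ is the same for all $x$ such that $P_v(x)$ is similar to $P_v$. Call it $\omega_v$, and choose $\omega_v$ arbitrarily if there is no such $x$. The points counted in Theorem \ref{main} then lie in $\Sigma(h^C)$.

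If a smooth geometrically connected $Z\subseteq X$ has positive dimension, then the period map is not constant on it. By Theorem \ref{hodge}, $H_Z$ is semisimple and non-trivial, so it is transverse by Lemma \ref{first}. Hence the terminal subvarieties are points, and Theorem \ref{covering} gives Theorem \ref{main}.

For Corollary \ref{main2}, apply Theorem \ref{main} to each $X_a$ of Lemma \ref{moduli} and to the polynomials $P_v^{\delta}$. By Lemma \ref{moduli}.(ii), the moduli point of $Y$ satisfies condition (ii) of the theorem, the excluded set being the bad primes of $Y$.\qed

\begin{remark}
The range of primes in Theorem \ref{main} cannot be reduced to $o(h)$. Suppose that $X$ is open in $\A^1_{\Q}$, and fix an integer point of $X$. The integers of height at most $h$ which are congruent to it modulo every prime $p\le h/2$ have the same Euler factors as it does at its good primes $p\le h/2$. There are exponentially many of them.
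\end{remark}

\subsection{Proof of Theorem \ref{main3}}\label{pfmain3}

Take the decomposition of $\mathcal{A}_g$ given by Lemma \ref{moduli}. Put $r=2g\delta$ and choose $m$ as in Section \ref{pfmain}. Each product $X_a\times X_b$ carries two families. Apply Theorem \ref{covering} to it, with the test family of Lemma \ref{second} and with $2h$ in place of $h$. Altogether we obtain $h^{O(1)}$ terminal subvarieties. Let $\mathcal{E}_h$ be the set of values of the first projection on those of them on which it is constant. Then $\#\mathcal{E}_h\le h^{O(1)}$.

Let $A,A'$ have size at most $h$, with moduli points $x\in X_a(K)$ and $y\in X_b(K)$. Suppose that $A$ is Hodge generic and that $x\notin\mathcal{E}_h$. Suppose also that $P_v(A)$ and $P_v(A')$ are similar at all good primes with $Nv\le h^C$, where $C$ is sufficiently large. We must show that $A$ and $A'$ are isogenous over $\overline{K}$.

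By Lemma \ref{moduli}.(ii), the polynomials $P_v(x)$ and $P_v(y)$ are similar at all primes in this range which are good for $(x,y)$, apart from a set of weight at most $2h$. At those primes $\Phi(\theta_v(x),\theta_v(y))=0$. So $(x,y)$ lies on one of our terminal subvarieties $Z$. Since $x\notin\mathcal{E}_h$, the first projection is not constant on $Z$. In particular $Z$ is not a point, so $H_Z$ is not transverse.

Choose a connected finite \'etale cover $Z'\to Z_{\CC}$ which splits the pullbacks of $X_a'$ and $X_b'$. Over $Z'$, the first family is a disjoint union of $\delta$ principally polarized abelian schemes with the same classifying map. Their geometric generic fibres are isomorphic, so their monodromy representations are isomorphic on a subgroup of finite index. Let $\mathcal{A}$ be one of them, and let $\mathcal{A}'$ be obtained in the same way from the second family. The two projections of $H_Z$ are then $V_1^{\oplus\delta}$ and $V_2^{\oplus\delta}$, where $V_1$ and $V_2$ are the representations on the first cohomology of $\mathcal{A}$ and $\mathcal{A}'$.

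One fibre of $\mathcal{A}$ is $A_{\CC}$, so the generic Mumford--Tate group of $\mathcal{A}$ is $\mathrm{GSp}_{2g}$. The classifying map of $\mathcal{A}$ is not constant. By Theorem \ref{hodge}, its connected monodromy group is a non-trivial connected normal subgroup of $\mathrm{Sp}_{2g}$, hence is all of $\mathrm{Sp}_{2g}$. Lemma \ref{second} now gives $V_1\cong V_2$.

Pass to a further finite \'etale cover on which the joint algebraic monodromy group is connected. The monodromy invariants in the local system $\mathrm{Hom}(H^1(\mathcal{A}',\Q),H^1(\mathcal{A},\Q))$ then form a line, spanned by an isomorphism. By Theorem \ref{hodge}.(i), this line is a Hodge structure of weight zero, so it has type $(0,0)$. Thus the fibres of $\mathcal{A}$ and $\mathcal{A}'$ are isogenous at every point. At a point above $(x,y)$ we find that $A$ and $A'$ are isogenous over $\CC$, and hence over $\overline{K}$.\qed

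\begin{remark}
The method sees only moduli points, which is why Corollary \ref{main2} and Theorem \ref{main3} are statements over $\overline{K}$. A family of twists of a fixed variety has finite monodromy, and Proposition \ref{curve} gives no saving for it. Separating twists is a question about least non-residues, on which we have nothing to add.
\end{remark}

\end{document}
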